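\documentclass[10pt, reqno]{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}

\begin{document}

\title{Volume of balls in non-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a complete Riemannian $n$-manifold and let $R\leq \inj(M)$. We prove that for large $n$, unless $M$ is homeomorphic to a sphere, every ball of radius $(1+\epsilon)R$ has more than $(\log n)^{1/5}$ times the volume of the round sphere of injectivity radius $R$. No curvature bound is assumed. Thus the pinching constant in Croke's isoembolic sphere theorem, for which known results give $\frac32$, tends to infinity with the dimension. The method also gives the optimal order $\sqrt n$ when the Ricci curvature is nonnegative, and an upper bound for the first eigenvalue of a non-sphere.
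\end{abstract}

\maketitle

\section{Introduction}

Throughout, $M$ is a complete connected Riemannian manifold without boundary, of dimension $n\geq2$ and injectivity radius $\inj(M)$. Balls $B(p,r)$ are open, and $\alpha(n)$ is the volume of the unit $n$-sphere. When $M$ is closed we put
$$K(M)=\frac{\Vol(M)}{\alpha(n)(\inj(M)/\pi)^n}.$$

Berger's isoembolic inequality \cite{Be} says that $K(M)\geq1$, with equality only for round spheres. Its local form, that a ball of radius $R\leq\frac12\inj(M)$ has at least the volume of a hemisphere of radius $R$, was a conjecture for several decades (see \cite{CK}). Chambers, Croke, Liokumovich and Wen \cite{CCLW} proved it on surfaces for $R$ up to half the convexity radius. Li \cite{Li} has recently proved it in full, together with the bound
\begin{equation}\label{Liball}
\Vol B(p,R)\geq\alpha(n)(R/\pi)^n\qquad\text{for }R\leq\inj(M).
\end{equation}

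We ask how much more volume is needed when $M$ is not a sphere. Croke \cite{Cr2} showed that $M$ is homeomorphic to $S^n$ if $K(M)$ is close enough to $1$. A closed manifold that is not a sphere contains three disjoint balls of radius $\frac12\inj(M)$, so Li's theorem extends this to $K(M)<\frac32$. The constant $\frac32$ was known earlier when the sectional curvature is at most $(\pi/\inj(M))^2$; see \cite{CI,LN}. In that setting it has been raised to $\frac32$ plus a small positive amount \cite{We,Na}.

The constant cannot be large in low dimensions, since $K(\mathbb RP^2)=2$ and $K(\mathbb CP^2)=3$. In high dimensions, the product of unit spheres has $K(S^{n-1}\times S^1)\sim\sqrt{2\pi n}$. This suggests the following.

\begin{conjecture}\label{conj}
There is a $c>0$ such that every closed $n$-manifold with $K(M)<c\sqrt n$ is homeomorphic to $S^n$.
\end{conjecture}

We do not reach the rate $\sqrt n$ in general, but we prove that the pinching constant does tend to infinity. Moreover, it is enough to know the volume of a single ball, only slightly larger than the one in \eqref{Liball}.

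\begin{theorem}\label{Main}
For every $\epsilon>0$ there is an $n_0$ such that the following holds for $n\geq n_0$. If for some $p\in M$ and some $0<R\leq\inj(M)$
$$\Vol B(p,(1+\epsilon)R)\leq(\log n)^{1/5}\,\alpha(n)\Big(\frac R\pi\Big)^n,$$
then $M$ is homeomorphic to $S^n$.
\end{theorem}

\begin{corollary}
For all large $n$, a closed $n$-manifold with $K(M)\leq(\log n)^{1/5}$ is homeomorphic to $S^n$.
\end{corollary}

\bigskip

The logarithm comes from a search for a scale at which the volume is concentrated. If concentration is known for another reason, the same proof gives more. Let $\lambda_1$ be the first nonzero eigenvalue of the Laplacian.

\begin{theorem}\label{Second}
There is an absolute constant $c>0$ with the following properties. Let $M$ be a closed $n$-manifold that is not homeomorphic to $S^n$.
\begin{enumerate}
\item[(a)] If $M$ has nonnegative Ricci curvature, then $K(M)\geq c\sqrt n$.
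\item[(b)] Without any curvature assumption, $K(M)\geq c\exp\big(c\min\{n,\inj(M)\sqrt{\lambda_1}\}\big)$.
\end{enumerate}
\end{theorem}

The order in (a) is attained by $S^{n-1}\times S^1$. Part (b) bounds $\lambda_1\inj(M)^2$ by a constant times $\log^2(2K(M))$, unless $K(M)$ is exponentially large in $n$.

\bigskip

We use two earlier tools: the Berger--Kazdan inequality, applied in the manner of \cite{Cr1}, and Li's method of integrating a weighted radial speed along chords. Lemma \ref{chord} and the upper bound in Lemma \ref{balls} are essentially due to Li; we need other weights than his, so we include the proofs. The use of concentration of measure to obtain topological conclusions goes back to Gromov and Milman \cite{GM}.

\section{The Proof}

After rescaling we assume $\inj(M)\geq\pi$. Put $C_z=M\setminus B(z,\pi)$. We will find points $z,q$ with $C_z\cap C_q=\emptyset$, so that $M$ is a union of two open cells.

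The idea is a count. Measure volume in units of $\alpha(n)$. If the volume is concentrated, then for any point $w$ the points at distance at least $\pi-s$ from $w$ have volume at most about $\sin^ns$. A point of $C_z\cap C_q$ is the center of a ball of volume about $\sin^n s$, all of whose points are that far from both $z$ and $q$. For independent $z$ and $q$ there is only about $\sin^{2n}s$ of such volume, which is too little. In general the volume need not be concentrated. We will isolate a concentrated piece surrounded by an almost empty layer, and show that for most $z$ in this piece the connected set $C_z$ cannot get out.

\bigskip

All sets are Borel. Write $m=\Vol/\alpha(n)$, $d_x=d(x,\cdot)$ and $N_r(A)=\{\dist(\cdot,A)<r\}$. Let $SA$ be the set of unit vectors based in $A$, let $\gamma_\xi$ be the geodesic with initial vector $\xi$, and let $\mu$ be the Liouville measure with $\mu(SA)=m(A)$. It is invariant under the geodesic flow.

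Put $I=\int_0^\pi\sin^{n-1}t\,dt\leq2$ and $v(r)=I^{-1}\int_0^r\sin^{n-1}t\,dt$. This is the value of $m(B(x,r))$ on the unit sphere, and
$$\frac{\sin^nr}{2n}\leq v(r)\leq\frac{\sin^nr}2\qquad(0\leq r\leq\pi/2).$$
Let $\omega$ be the first coordinate of a uniformly random unit vector in $\mathbb R^n$. We use the standard estimates
$$\mathbb P\big(|\omega|>\sqrt{1-\varphi^2}\big)\leq\varphi^{n-1},\qquad\E e^{n\omega^2/4}\leq\sqrt2,\qquad\E|\omega|\leq n^{-1/2}.$$

Given a $1$-Lipschitz function $f$, a set $D$ and a function $\varphi:D\to[0,1]$, call a time $t\in[-\pi,\pi]$ \emph{fast} for $\xi$ if
$$\gamma_\xi(t)\in D\quad\text{and}\quad|(f\circ\gamma_\xi)'(t)|>\sqrt{1-\varphi(\gamma_\xi(t))^2}.$$
Rademacher's theorem, the invariance of $\mu$ and the first estimate above give
\begin{equation}\label{fast}
\int_{SM}|\{\text{fast times for }\xi\}|\,d\mu(\xi)\leq2\pi\int_D\varphi^{n-1}\,dm.
\end{equation}

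Our first lemma says that small sets expand quickly.

\begin{lemma}\label{expand}
For every set $U$,
\begin{equation}\label{stay}
\mu\{\xi:\gamma_\xi[0,\pi]\subset U\}\leq2\,m(U)^2.
\end{equation}
If $0<r\leq1/3600$ and $m(A)\geq e^{-nr^3}$, then $m(N_r(A))\geq\frac1{16}$.
\end{lemma}

{\bf Proof:} Let $J_\xi(s,t)$ be the volume density at $\gamma_\xi(t)$ in polar coordinates about $\gamma_\xi(s)$. The Berger--Kazdan inequality \cite[Appendices D, E]{Bes} states that, in the absence of conjugate points at distance less than $\pi$,
$$\int_0^\pi\!\int_s^\pi J_\xi(s,t)\,dt\,ds\geq\frac\pi2I.$$
Let $E$ be the set in \eqref{stay}. Computing $m(U)$ in polar coordinates about each point of $U$ and using invariance, we get
$$m(U)^2\geq I^{-1}\int_E\int_s^\pi J_\xi(s,t)\,dt\,d\mu$$
for every $s\in[0,\pi]$. Averaging over $s$ gives \eqref{stay}.

Now suppose $m(A)\geq a$ with $0<a\leq\frac1{16}$. Put $\ell=7\sqrt{\log(1/a)/n}$ and $U=N_\ell(A)$. We claim that $m(U)>\sqrt a/2$. If not, then by \eqref{stay} the $\xi\in SA$ whose geodesics leave $U$ by time $\pi$ have measure at least $a/2$. Let $f=\dist(\cdot,A)$ and $\psi(u)=e^{nu^2/4}-1$. For each such $\xi$, Jensen's inequality gives
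$$\int_0^\pi1_U(\gamma_\xi)\,\psi\big((f\circ\gamma_\xi)'\big)\,dt\geq\pi\psi(\ell/\pi).$$
Integrating, $\frac a2\psi(\ell/\pi)\leq(\sqrt2-1)m(U)\leq\sqrt a/4$. This is impossible, since $\psi(\ell/\pi)\geq a^{-1}-1$.

Hence $m(U)\geq a^{3/4}$. Start with $a=e^{-nr^3}$ and iterate until the lower bound exceeds $\frac1{16}$. The radii used add up to at most $7r^{3/2}\sum_{j\geq0}(3/4)^{j/2}<60r^{3/2}\leq r$.

\qed

Fix $x\in M$ and write $V(r)=m(B(x,r))$. A \emph{chord} is a maximal geodesic segment in $B(x,\pi/2)$. Since segments of length $\pi$ minimize, every chord has length at most $\pi$. For $0\leq\varphi<1$ put
$$\Lambda(\varphi)=(1-\varphi^2)^{-1/2},\qquad g(\varphi)=\E\big(\Lambda(\varphi)|\omega|-1\big)_+.$$
The derivative of $g$ with respect to $\Lambda$ is $\E\big(|\omega|\,1_{|\omega|>1/\Lambda}\big)=\varphi^{n-1}\E|\omega|$. Hence, with $c_n=\E|\omega|/(n+1)$,
\begin{equation}\label{gbound}
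c_n\varphi^{n+1}\leq g(\varphi)\leq c_n\varphi^{n+1}(1-\varphi^2)^{-3/2}.
\end{equation}

\begin{lemma}\label{chord}
Let $0<\rho<\pi/2$, and let $\varphi:(\rho,\pi/2)\to(0,1)$ satisfy $\int_\rho^{\pi/2}\Lambda(\varphi)\,dt\geq\pi/2$. Then
$$V(\rho)\leq\int_\rho^{\pi/2}g(\varphi)\,dV.$$
The function $\varphi_0(t)=\sin\rho/\sin t$ has $\int_\rho^{\pi/2}\Lambda(\varphi_0)\,dt=\pi/2$ and $v(\rho)=\int_\rho^{\pi/2}g(\varphi_0)\,dv$.
\end{lemma}

{\bf Proof:} Let $d=d_x\circ\gamma$ along a chord $\gamma$. If $\gamma$ meets $B(x,\rho)$, then $d$ crosses $(\rho,\pi/2)$ twice. So $\int_{d>\rho}\Lambda(\varphi(d))|d'|\,dt\geq\pi$, which is at least the length of $\gamma$. Therefore every chord satisfies
$$|\{d<\rho\}|\leq\int_{d>\rho}\big(\Lambda(\varphi(d))|d'|-1\big)_+\,dt.$$
Integrating over chords by Santal\'o's formula gives the inequality.

On the unit sphere a chord has length $\pi$ and $d'^2=1-b^2/\sin^2d$, where $b=\min\sin d$. Take $\varphi=\varphi_0$, whose integral is elementary. If $b<\sin\rho$, then $\Lambda|d'|\geq1$ on $\{d>\rho\}$ and both crossings are monotone, so the last display is an equality. If $b\geq\sin\rho$, both sides vanish.

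\qed

From now on $K\geq1$ is a number, and
$$\sigma=\Big(\frac{\log(Kn)}n\Big)^{1/3}$$
is assumed to be less than a small absolute constant. Then $n$ is large, $\sigma\geq n^{-1/3}$, and $Kn=e^{n\sigma^3}$. In particular each fixed power of $Kn$ that occurs below is less than $e^{n\sigma^2/100}$. We use this to absorb polynomial factors without further comment.

\begin{lemma}\label{balls}
We always have $V(\pi/2)\geq\frac12$. If $V(\pi/2)\leq K$, then
$$V(r)\leq K\sin^nr\quad(0<r\leq\pi/2),\qquad V(r)\geq e^{-n\sigma}\sin^nr\quad(0<r\leq1).$$
\end{lemma}

{\bf Proof:} Let $\theta=V/v$, so that $\theta(r)\to1$ as $r\to0$. The function $g(\varphi_0)$ is decreasing and is $O((t-\rho)^{-1/2})$ near $\rho$. So if $\theta\leq\theta(\rho)$ on $[\rho,r]$, integration by parts gives
\begin{equation}\label{parts}
\int_\rho^rg(\varphi_0)\,dV\leq\theta(\rho)\int_\rho^rg(\varphi_0)\,dv-g(\varphi_0(r))\,v(r)\big(\theta(\rho)-\theta(r)\big).
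\end{equation}
If $\theta\leq\theta(\rho)$ on $[\rho,\pi/2]$, then \eqref{parts} and Lemma \ref{chord} force $\theta(\rho)=\theta(\pi/2)$. Hence $\theta\leq\theta(\pi/2)=2V(\pi/2)$ everywhere. This proves the first two assertions.

For the third, put $\beta=\sigma/4$ and $r_1=e^{-\beta}r$, and suppose that $V(r)<e^{-4\beta n}\sin^nr$. Then $V(r)<e^{-3\beta n}\sin^nr_1$. Choose $r_0<r_1$ with $\theta(r_0)\geq\frac12$, and let $\rho$ maximize $\theta$ on $[r_0,r_1]$. Since $\sin^n\rho/4n\leq V(\rho)\leq V(r)$, we have $\sin\rho\leq e^{-2\beta}\sin r_1$. Define
$$\varphi=\varphi_0\text{ on }(\rho,r_1),\qquad\varphi=e^\beta\varphi_0\text{ on }[r_1,r],\qquad\varphi=e^{-\beta^2/2}\varphi_0\text{ on }(r,\pi/2).$$
On $[r_1,\pi/2)$ we have $\varphi\leq e^{-\beta}$, so $1-\varphi^2\geq\beta$ there.

This $\varphi$ is admissible in Lemma \ref{chord}. Indeed, the derivative of $\Lambda$ with respect to $\log\varphi$ is the increasing function $h(\varphi)=\varphi^2(1-\varphi^2)^{-3/2}$. Let $h_0=h(\varphi_0(r))$. The change on $[r_1,r]$ raises $\int\Lambda$ by at least $(r-r_1)\beta h_0\geq\frac12\beta^2rh_0$. The change on $(r,\pi/2)$ lowers it by at most
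$$\frac{\beta^2}2\,h_0\int_r^{\pi/2}\frac{\sin^2r}{\sin^2t}\,dt\leq\frac12\beta^2rh_0.$$
So Lemma \ref{chord}, together with \eqref{parts} on $[\rho,r_1]$, gives
$$\theta(\rho)\int_{r_1}^{\pi/2}g(\varphi_0)\,dv\leq\int_{r_1}^{\pi/2}g(\varphi)\,dV.$$
Apply \eqref{gbound} and divide by $c_n\sin^{n+1}\rho$. The upper bound on $V$ gives $\int_r^{\pi/2}\sin^{-n-1}t\,dV\leq(n+1)K/\sin r$, and we obtain
$$\frac14\cot r_1\leq\frac{\beta^{-3/2}}{\sin r_1}\Big(e^{-\beta n}+(n+1)Ke^{-\beta^2n/2}\Big).$$
This is false for small $\sigma$, because $\cos r_1>\frac12$.

\qed

Both theorems will follow from the next criterion.

\begin{proposition}\label{criterion}
There is an absolute constant $\eta_0>0$ with the following property. Let $0<\eta\leq\eta_0$ and $\delta=\eta^{20}$, and suppose $\sigma\leq\delta^{17}$. Suppose that $L\subset M$ satisfies
$$m(L)\geq\tfrac1{16},\qquad m(N_{\pi/2+10\eta}(L))\leq K,$$
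and that any two subsets of $N_{9\eta}(L)$ of measure at least $\frac1{16}$ are at distance at most $2\delta$. Then $M$ is homeomorphic to $S^n$.
\end{proposition}

We assume these hypotheses until the proposition is proved, taking $\eta_0$ as small as needed. Lemma \ref{balls} applies at every point of $N_{9\eta}(L)$. Put
$$s=\eta^5=\delta^{1/4},\qquad d_L=\dist(\cdot,L),\qquad\Omega=N_{8\eta}(L),\qquad T=\Omega\setminus N_{2\eta}(L).$$
Lemma \ref{expand} has two consequences. First,
\begin{equation}\label{conc}
A,A'\subset\Omega,\quad m(A),m(A')\geq e^{-n\delta^3}\quad\Longrightarrow\quad\dist(A,A')\leq4\delta.
\end{equation}
Second, since $N_\eta(T)$ lies in $N_{9\eta}(L)$ at distance at least $\eta$ from $L$,
\begin{equation}\label{thin}
m(T)\leq e^{-n\eta^3}.
\end{equation}

We next show that geodesics issuing from a small ball tend to avoid small sets. For $\xi\in SB(x,\delta)$, the \emph{forward chord} is the part $t\geq0$ of the chord of $B(x,\pi/2)$ through $\xi$. The backward part has length at least $\pi/2-\delta$, so the forward chord has length at most $\pi/2+\delta$.

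\begin{lemma}\label{avoid}
Let $x\in N_{9\eta}(L)$.
\begin{enumerate}
\item[(a)] Let $U\subset B(x,\pi/2)\setminus B(x,2\delta)$ satisfy $m(U\cap B(x,r))\leq e^{-n\delta^4}\sin^nr$ for all $r\leq\pi/2$. Then for at least $\frac34$ of the $\xi\in SB(x,\delta)$, the chord through $\xi$ spends time less than $\delta^2$ in $U$.
\item[(b)] Let $U\subset M$ satisfy $m(U)\leq e^{-n\delta^3}$. Then for at least $\frac34$ of the $\xi\in SB(x,\delta)$, the forward chord is not contained in $U$.
\end{enumerate}
\end{lemma}

{\bf Proof:} Put $\beta=\delta^4$, $\tau=\delta^{16}/100$ and $b=(1-\tau)\sin\delta$. On $D=\{\delta\leq d_x<\pi/2\}$ let $\varphi=b/\sin d_x$ outside $U$ and $\varphi=e^\beta b/\sin d_x$ on $U$. Then $\varphi<1$.

If a set $A\subset B(x,\pi/2)$ has $m(A\cap B(x,r))\leq Q\sin^nr$ for all $r\leq\pi/2$, then $\int_A\sin^{1-n}d_x\,dm\leq Qn$. Hence $\int_D\varphi^{n-1}dm\leq(K+1)nb^{n-1}$. By \eqref{fast} with $f=d_x$, the vectors with total fast time more than $\tau$ have measure at most
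$$\frac{2\pi}\tau(K+1)n\,b^{n-1}\leq e^{n\sigma-n\tau/2}\sin^n\delta\leq\frac14m(B(x,\delta)).$$
The last step uses $\tau\geq6\sigma$ and Lemma \ref{balls}.

Consider any other $\xi\in SB(x,\delta)$, and let $t_U$ be the time its chord spends in $U$. Put $d=d_x\circ\gamma_\xi$ and $F(r)=\Lambda(b/\sin r)$. On $[\delta,\pi/2]$ we have $F\leq\tau^{-1/2}$. At a time in $D$ which is not fast, $F(d)|d'|\leq1$. If in addition the point lies in $U$, then $F(d)|d'|\leq1-\beta b^2$. The chord crosses $D$ twice and has length at most $\pi$, so
$$2\int_\delta^{\pi/2}F\,dr\leq\int_{d\geq\delta}F(d)|d'|\,dt\leq\pi+\sqrt\tau-(t_U-\tau)\beta b^2.$$
The left side equals
$$\pi-2\arcsin\sqrt{\frac{\sin^2\delta-b^2}{1-b^2}}\geq\pi-\sqrt\tau.$$
Since $\beta b^2\geq\delta^6/4$, we get $t_U\leq\tau+\frac45\delta^2<\delta^2$. This proves (a).

For (b), apply (a) to the intersection of $U$ with the shell $\{\pi/2-\delta^2\leq d_x<\pi/2\}$. The hypothesis holds because $\cos^n(\delta^2)\geq e^{-n\delta^4}$. Every forward chord spends time at least $\delta^2$ in the shell.

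\qed

Call a point $w$ \emph{central} if $m(\Omega\cap B(w,\pi/2))\geq e^{-n\delta^3}$. The next lemma bounds the volume far from a central point by the spherical value, up to a small error in the exponent. It is essential that a single set $G$ works for all $w$.

\begin{lemma}\label{tail}
There is a set $G\subset N_{2\eta}(L)$ with $m(L\setminus G)\leq e^{-n\eta^3/2}$ such that every central point $w$ satisfies
$$m\{z\in G:d(z,w)\geq\pi-s\}\leq e^{5ns}\sin^ns.$$
\end{lemma}

{\bf Proof:} Suppose $A\subset\Omega$ and $E\subset SM$, and that $E$ contains at least $\frac14$ of $SB(y,\delta)$ for every $y\in A$. Integrating over $y\in A$ and using both bounds of Lemma \ref{balls}, we get
\begin{equation}\label{fubini}
m(A)\leq4Ke^{n\sigma}\mu(E).
\end{equation}

Put $G_0=N_{2\eta}(L)$. Given $G_j$, call $\xi$ \emph{$j$-bad} if $\gamma_\xi|_{[0,\pi]}$ spends time more than $\delta^2$ in $\Omega\setminus G_j$. Let $G_{j+1}$ be the set of $y\in G_j$ for which at most $\frac14$ of $SB(y,\delta)$ is $j$-bad. The $j$-bad vectors have measure at most $\pi\delta^{-2}m(\Omega\setminus G_j)$. So \eqref{fubini} gives
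$$m(\Omega\setminus G_{j+1})\leq e^{2n\sigma}m(\Omega\setminus G_j).$$
Let $k=\lceil\pi/(2\delta)\rceil\leq2/\delta$ and $G=G_k$. By \eqref{thin}, $m(\Omega\setminus G)\leq e^{-n\eta^3/2}$. Note also that if $\xi$ is based in $N_{3\eta}(L)$ and is not $j$-bad, then $\gamma_\xi[0,\pi]\subset\Omega$, because $T\subset\Omega\setminus G_j$.

Now let $w$ be central, and put
$$f=d_w-\frac\pi2-4\sqrt\delta,\qquad U=\Omega\cap\{f>-3\sqrt\delta\}.$$
The set $U$ is at distance at least $\sqrt\delta$ from $B(w,\pi/2)$, so $m(U)\leq e^{-n\delta^3}$ by \eqref{conc}. Let $Q_j=Ke^{n\delta^2+2jn\sigma}$. We prove by induction on $j\leq k$ that
\begin{equation}\label{induct}
m(G_j\cap\{f\geq a\})\leq Q_j\cos^{n-1}a\qquad\text{if }0\leq a\leq(j+1)\delta\text{ and }a<\pi/2.
\end{equation}
For $a\leq\delta$ this follows from $m(\Omega)\leq K$. So let $j\geq1$ and $a>\delta$.

Let $E$ be the set of $\xi$ which are not $(j-1)$-bad, have $f(\gamma_\xi(0))\geq a-\delta$, and have $f(\gamma_\xi(t))\leq-3\sqrt\delta$ for some $t\in[0,\pi/2+\delta]$, and for which $\gamma_\xi[0,\pi]\subset\Omega$. By Lemma \ref{avoid}(b) and the definition of $G_j$, the set $E$ contains at least half of $SB(y,\delta)$ for every $y\in G_j\cap\{f\geq a\}$.

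We use \eqref{fast} with
$$D=G_{j-1}\cap\{-3\sqrt\delta<f<a-\delta\},\qquad\varphi=\frac{\cos a}{\cos f_+},$$
where $f_+=\max(f,0)$. The induction hypothesis and the layer cake formula give
$$\int_D\varphi^{n-1}dm\leq Q_{j-1}\cos^{n-1}a\,\Big(1+(n-1)\log\frac1{\cos(a-\delta)}\Big)\leq n^2Q_{j-1}\cos^{n-1}a.$$

We claim that every $\xi\in E$ has total fast time at least $\delta^2$. Let $F(u)=\Lambda(\cos a/\cos u_+)$ for $u\leq a-\delta$. Since $\cos^2(a-\delta)-\cos^2a=\sin\delta\,\sin(2a-\delta)\geq\sin^2\delta$, we have $F\leq2/\delta$. Suppose the claim fails for $\xi$. Then $F(f)\,|(f\circ\gamma_\xi)'|\leq1$ at all times in $[0,\pi]$ with $-3\sqrt\delta<f<a-\delta$, apart from a set of times of measure at most $2\delta^2$. Hence
$$\int_{-3\sqrt\delta}^{a-\delta}F\,du\leq\frac\pi2+\delta+2\delta^2\cdot\frac2\delta=\frac\pi2+5\delta.$$
On the other hand, using $\arccos(1-u)\leq2\sqrt u$ for $u\in[0,1]$,
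$$\int_{-3\sqrt\delta}^{a-\delta}F\,du=\frac{3\sqrt\delta}{\sin a}+\arcsin\frac{\sin(a-\delta)}{\sin a}\geq\frac{3\sqrt\delta}{\sin a}+\frac\pi2-2\sqrt{\frac\delta{\sin a}}\geq\frac\pi2+\sqrt\delta.$$
This contradiction proves the claim.

So \eqref{fast} gives $\mu(E)\leq2\pi\delta^{-2}n^2Q_{j-1}\cos^{n-1}a$, and \eqref{fubini} gives \eqref{induct}.

Finally take $j=k$ and $a=\pi/2-s-4s^2$, recalling that $\sqrt\delta=s^2$. Since $Q_k\leq e^{n\delta}$ and $\cos a\leq(1+4s)\sin s$, the lemma follows.

\qed

We also need to know that the points near $L$ which are not central are rare, and remain rare after thickening. Let
$$Y=\big\{y\in M:\ m(T\cap B(y,r))\geq e^{-n\delta^4}\sin^nr\ \text{ for some }r\in[\eta,\pi/2]\big\}.$$

\begin{lemma}\label{rare}
The set $Y$ has the following properties.
\begin{enumerate}
\item[(a)] $m(N_{2s}(Y))\leq e^{-n\eta^3/2}$.
\item[(b)] $Y$ contains every point with $d_L=3\eta$.
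\item[(c)] Every point of $N_{4\eta}(L)\setminus Y$ is central.
\end{enumerate}
\end{lemma}

{\bf Proof:} If $w\in N_{2s}(Y)$, then
$$m(T\cap B(w,r+3s))\geq e^{-n\delta^4}\sin^nr$$
for one of the at most $2/s$ radii $r=\eta+is\leq\pi/2$, $i=0,1,\dots$. For each such $r$,
$$\int_Mm(T\cap B(w,r+3s))\,dm(w)=\int_Tm(B(u,r+3s))\,dm(u)\leq m(T)\,Ke^{3ns/\eta}\sin^nr.$$
Here we used Lemma \ref{balls}, or the bound $m(B(u,r+3s))\leq K$ when $r+3s>\pi/2$. Since $s/\eta=\eta^4$, part (a) follows from \eqref{thin} and Markov's inequality.

If $d_L(y)=3\eta$, then $B(y,\eta)\subset T$, and (b) follows from Lemma \ref{balls}.

For (c), let $y\in N_{4\eta}(L)$ be non-central, and apply Lemma \ref{avoid}(b) to $\Omega\cap B(y,\pi/2)$. At least $\frac34$ of the forward chords from $B(y,\delta)$ leave $\Omega$. Each of these spends time at least $2\eta$ in $\{6\eta\leq d_L<8\eta\}$, which lies in $T\setminus B(y,\eta)$. So the conclusion of Lemma \ref{avoid}(a) fails for $U=(T\cap B(y,\pi/2))\setminus B(y,\eta)$. Its hypothesis must then fail too, which shows that $y\in Y$.

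\qed

\bigskip

{\bf Proof of Proposition \ref{criterion}:} Consider the open set
$$O=\{x\in N_{3\eta}(L):\dist(x,Y)>s\}.$$
By Lemma \ref{rare}(c), for $x\in\overline O$ the ball $B(x,s)$ consists of central points of $\Omega$. By Lemma \ref{rare}(b), a point $x\in\partial O$ has $\dist(x,Y)=s$, so in this case also $B(x,s)\subset N_{2s}(Y)$.

Let $Z_1$ be the set of $z\in G$ for which $C_z$ meets $\partial O$. We estimate the measure of the set of pairs $(z,w)$ with $z\in Z_1$, $w\in N_{2s}(Y)$ central, and $d(z,w)\geq\pi-s$. For fixed $z$, the admissible $w$ include a ball $B(x,s)$ with $x\in C_z\cap\partial O$. For fixed $w$ we use Lemma \ref{tail}. With Lemmas \ref{balls} and \ref{rare}(a), this gives
$$m(Z_1)\,e^{-n\sigma}\sin^ns\leq e^{-n\eta^3/2}\,e^{5ns}\sin^ns.$$
The factors $\sin^ns$ cancel, and $m(Z_1)\leq e^{-n\eta^3/4}$.

Let $Z_2$ be the set of $z\in G$ for which $C_z$ misses $O$. For $\xi\in SZ_2$ we have $\gamma_\xi(\pi)\notin O$. So either $\gamma_\xi(\pi)\in N_{2s}(Y)$, or $\gamma_\xi|_{[0,\pi]}$ spends time at least $\eta$ in $T$. By invariance,
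$$m(Z_2)\leq m(N_{2s}(Y))+\frac\pi\eta\,m(T)\leq2e^{-n\eta^3/2}.$$
It follows that $G'=G\setminus(Z_1\cup Z_2)$ has measure at least $\frac1{32}$.

Each $C_z$ is connected. Indeed, it contains the connected set $\exp_z(\pi S_zM)$, and every point of $C_z$ is joined to that set inside $C_z$ along a minimizing geodesic from $z$. Hence $C_z\subset O$ for all $z\in G'$.

Suppose that $C_z\cap C_q\neq\emptyset$ for all $z,q\in G'$. Count the triples $(z,q,w)$ in which $z,q\in G'$ and $w\in\Omega$ is central and at distance at least $\pi-s$ from both $z$ and $q$. For fixed $(z,q)$, the admissible $w$ include a ball $B(x,s)$ with $x\in C_z\cap C_q$. So
$$2^{-10}e^{-n\sigma}\sin^ns\leq K\big(e^{5ns}\sin^ns\big)^2,$$
which is false because $s$ is small.

Thus $M=B(z,\pi)\cup B(q,\pi)$ for some $z$ and $q$. In particular $M$ is compact, and it is the union of two open sets homeomorphic to $\mathbb R^n$. By Brown's generalized Schoenflies theorem, such a manifold is homeomorphic to $S^n$ (see \cite{Br} and \cite[Theorem 1.8.4]{Ru}).

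\qed

\bigskip

{\bf Proof of Theorem \ref{Main}:} Rescale so that $R=\pi$, and put $K=(\log n)^{1/5}$. Define
$$t_0=\frac1{\log n},\qquad t_{j+1}=\Big(\frac{t_j}{10}\Big)^{20},\qquad R_0=\frac\pi2,\qquad R_{j+1}=R_j+t_j.$$
For large $n$ we have $t_0\leq\eta_0$, $t_{j+1}\geq t_j^{21}$, $R_j\leq\pi/2+2t_0$ and $m(B(p,\pi+3t_0))\leq K$. Put
$$\kappa_j=\inf\big\{m(N_{t_j}(A)):A\subset B(p,R_j),\ m(A)\geq\tfrac1{16}\big\}.$$
The ball $B(p,\pi/2)$ is a competitor by Lemma \ref{balls}, so $\frac1{16}\leq\kappa_j\leq K$. Let $k$ be the least integer with $2^k>16K$. Then $\kappa_j<2\kappa_{j+1}$ for some $j<k$.

Put $\eta=t_j/10$ and $\delta=t_{j+1}=\eta^{20}$. Choose $L\subset B(p,R_j)$ with $m(L)\geq\frac1{16}$ and $m(N_{10\eta}(L))<2\kappa_{j+1}$. Then $N_{\pi/2+10\eta}(L)\subset B(p,\pi+3t_0)$ has measure at most $K$.

Let $A,A'\subset N_{9\eta}(L)$ have measure at least $\frac1{16}$. They lie in $B(p,R_{j+1})$, so $N_\delta(A)$ and $N_\delta(A')$ are subsets of $N_{10\eta}(L)$ of measure at least $\kappa_{j+1}$. These subsets must intersect, so $\dist(A,A')\leq2\delta$.

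Finally, $\log_221<4.4$, so $21^k=O((\log n)^{0.88})$. For large $n$ this gives
$$\delta\geq t_0^{\,21^k}\geq n^{-1/68},\qquad\sigma\leq n^{-1/4}\leq\delta^{17}.$$
Proposition \ref{criterion} now applies.

\qed

\bigskip

{\bf Proof of Theorem \ref{Second}:} Rescale so that $\inj(M)=\pi$, and let $K=K(M)=m(M)\geq1$. By decreasing $c$ we may assume that $n$ is large. Put $\delta_0=\eta_0^{20}$. If $\sigma>\delta_0^{17}$, then $K$ is exponentially large in $n$ and both assertions hold. Otherwise, Proposition \ref{criterion} with $L=M$ shows that there are sets $A,A'$ of measure at least $\frac1{16}$ at distance $\ell>2\delta_0$.

By \cite{GM}, two sets that each carry at least a fraction $\kappa$ of the volume are at distance at most $C\lambda_1^{-1/2}\log(2/\kappa)$, where $C$ is an absolute constant. Taking $\kappa=1/(16K)$ gives (b).

For (a), let $U$ be a smooth domain with $m(U)=\frac1{16}$. By \eqref{stay}, the vectors in $SU$ whose geodesics leave $U$ by time $\pi$ have measure at least $\frac7{128}$. By Santal\'o's formula, their measure is at most $\frac\pi2\,\E|\omega|\,\mathrm{Area}(\partial U)/\alpha(n)$. Therefore $\mathrm{Area}(\partial U)\geq\alpha(n)\sqrt n/30$.

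The isoperimetric profile of a closed manifold with nonnegative Ricci curvature is concave \cite{Ba}, and it is symmetric under passing to complements. So the same lower bound holds for the perimeter of every set with measure in $[\frac1{16},K-\frac1{16}]$. This includes $N_t(A)$ for $0<t<\ell$. The coarea formula gives $K\geq\ell\sqrt n/30\geq\delta_0\sqrt n/15$.

\qed

\end{document}
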